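\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\tc}{{\mathbf{TC}}}
\newcommand{\cat}{{\mathrm{cat}}}
\newcommand{\secat}{{\mathrm{secat}}}
\newcommand{\zcl}{{\mathrm{zcl}}}
\newcommand{\btc}{\overline{\tc}}
\newcommand{\bcat}{\overline{\cat}}
\newcommand{\bsec}{\overline{\secat}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{ $\diamond$\par\medskip}
\newenvironment{example}{\par\medskip\noindent{\bf Example.} }{\par\medskip}
\newenvironment{remark}{\par\medskip\noindent{\bf Remark.} }{\par\medskip}

\title{Topological complexity of large products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
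\sloppy
\maketitle

\begin{abstract}
Farber bounded the topological complexity $\tc(X)$ from below by products of
zero-divisors in cohomology and proved a product inequality. From these he found
$\tc(X^n)$ when $X$ is a sphere, which covers the robot arm with $n$ bars.
We determine the leading term of $\tc(X^n)$ for every connected finite complex $X$.
First, the zero-divisor bound, taken in complex cobordism with local coefficients,
is exact up to $o(n)$. Second, formal group laws over valuation rings give
real-valued lower bounds $\tc_V(X)$ which are additive under products, and
$\lim \tc(X^n)/n$ is the largest of them. Both results hold for the Schwarz genus
of any fibration over a finite complex. In particular we obtain a formula for the
growth rate of the sequential topological complexities $\tc_r(X)$, the subject of a
question of Farber and Oprea.
\end{abstract}

\section{The complexity per factor}

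A machine assembled from $n$ independent copies of one mechanism has configuration
space $X^n$, where $X$ is the configuration space of one copy. We always assume that
$X$ is a connected finite CW complex. Its fundamental group is arbitrary.

Following Farber \cite{F1}, let $\tc(X)$ be the least number of open sets covering
$X\times X$ on each of which a path from $A$ to $B$ can be chosen continuously in
$(A,B)$. We normalize the Lusternik--Schnirelmann category in the same way, so that
$\tc=\cat=1$ for a point. Farber proved that $\tc(X)$ exceeds the length of any
nonzero product of zero-divisors in the cohomology of $X\times X$, and that
$\tc(X\times Y)\le\tc(X)+\tc(Y)-1$. For powers of a sphere the two estimates meet.

What is $\tc(X^n)$ for other spaces? The two estimates can differ by a multiple of
$n$. For $X=Sp(2)$ one has $\tc(X)=\cat(X)=4$ by \cite{F2} and \cite{Sch}, and they
give only $2n+1\le\tc(X^n)\le 3n+1$. So even the leading term is in question. It
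exists, because $\tc(X^n)-1$ and $\cat(X^n)-1$ are subadditive in $n$.

\begin{definition}
The complexity per factor and the category per factor of $X$ are
$$\btc(X)=\lim_{n\to\infty}\frac{\tc(X^n)}{n},\qquad
\bcat(X)=\lim_{n\to\infty}\frac{\cat(X^n)}{n}.$$
\end{definition}

The second number also concerns motion planning. Let $\tc_r(X)$ be the complexity of
planning a motion through $r$ prescribed configurations. Then
$\cat(X^{r-1})\le\tc_r(X)\le\cat(X^r)$ by \cite{BGRT}, and so
$\bcat(X)=\lim\tc_r(X)/r$.

For a ring spectrum $R$, let $\zcl_R(X)$ be the zero-divisors-cup-length in
$R$-cohomology with arbitrary local coefficients (Definition \ref{height}).
Our first result says that Farber's lower bound is asymptotically exact when $R$ is
complex cobordism $MU$.

\begin{theorem}\label{mainA}
For every connected finite complex $X$,
$$\tc(X^n)=\zcl_{MU}(X^n)+o(n).$$
Moreover $\btc(X)\le\zcl_{MU}(X)\le\tc(X)-1$. The same holds for $\cat$ and the
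$MU$-cup-length with local coefficients.
\end{theorem}

The main result expresses the limit through a single copy of $X$. It uses
{\it valued theories} $V$ (Definition \ref{valued}). These are cohomology theories
obtained from $MU$ whose coefficient ring is the ring of integers of a field with a
real valuation. Each of them gives real numbers $\tc_V(X)$ and $\cat_V(X)$, which
measure the position of the unit class relative to a lattice in the cohomology of
$X\times X$, respectively of $X$.

\begin{theorem}\label{mainB}
Let $X$ and $Y$ be connected finite complexes.

(a) For every valued theory $V$ one has $0\le\tc_V(X)\le\tc(X)-1$ and
$$\tc_V(X\times Y)=\tc_V(X)+\tc_V(Y),$$
and likewise for $\cat_V$.

(b) The following maxima over all valued theories are attained, and
$$\lim_{n\to\infty}\frac{\tc(X^n)}{n}=\max_V\tc_V(X),\qquad
\lim_{r\to\infty}\frac{\tc_r(X)}{r}=\max_V\cat_V(X).$$
\end{theorem}

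The proofs take Sections 2--6. There are three steps. Unstable obstructions cost only
a bounded number of extra rules (Section 3). Stable obstructions which vanish in $MU$
cost $o(n)$ extra rules (Section 4). What is left is detected by one valuation
(Section 6).

\begin{remark}
The closest earlier results are rational. Hess \cite{H} identified the category of a
simply connected rational space with its module category, and F\'elix, Halperin and
Lemaire \cite{FHL} proved that it is additive. Module versions of $\tc$ and of the
sectional category, and their behaviour under products, are studied in \cite{JMP} and
\cite{CPV}. For finite complexes the category is not additive even when one factor is
a sphere, as Iwase showed \cite{I1}. Theorems \ref{mainA} and \ref{mainB} are integral
counterparts of the rational theorems, valid in the limit.

Farber and Oprea \cite{FO} asked whether $\tc_r(X)$ always grows with slope
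$\cat(X)-1$. This holds in many families (see \cite{GJ} for a recent one), but Farber,
Kishimoto and Stanley \cite{FKS} showed that it fails in general. We know of no earlier
formula for the slope, or for $\btc(X)$, which applies to all finite complexes.
\end{remark}

\section{Zero-divisors with local coefficients}

From now on $p:E\to B$ is a fibration with nonempty fibres over a connected finite
complex, and $\secat(p)$ is its Schwarz genus minus one. By \cite{Sz},
$\secat(p)\le k$ if and only if the fibrewise join $E^{*(k+1)}$ has a section;
also $\secat(p)\le\dim B$ and $\secat(p\times p')\le\secat(p)+\secat(p')$. Put
$$\bsec(p)=\lim \secat(p^n)/n.$$
The free and based path fibrations of $X$ have $\secat$ equal to $\tc(X)-1$ and
$\cat(X)-1$, and both constructions preserve products. It is therefore enough to prove
the theorems for $\secat$.

We work in the $\infty$-category of spectra, with sphere $\Sph$ and smash product
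$\otimes$. Rings and algebras of spectra are $A_\infty$, and commutative means
$E_\infty$. A {\it local system} $Y$ on $B$ is a functor from the singular complex of
$B$ to spectra. Its limit $\Gamma(B;Y)$ is its spectrum of sections. Since $B$ is
finite, $\Gamma(B;-)$ preserves colimits and turns external products into smash
products. We write $\one$ for the constant system $\Sph$, and $p_!$ for the left
adjoint of $p^*$.

The system $p_!\one$ has fibres $\Sigma^\infty_+E_b$. Define $Q$ and $e$ by the cofibre
sequence
$$p_!\one\longrightarrow\one\stackrel{e}{\longrightarrow}Q.$$
The fibres of $Q$ are $0$-connected. Call a class $y:\one\to Y$ a {\it zero-divisor}
if $p^*y=0$. For the free path fibration this says that $y$ vanishes on the diagonal.
By adjunction, $y$ is a zero-divisor exactly when it factors through $e$. Hence the
following number is the greatest length of a product of zero-divisors which is nonzero
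in $R$-cohomology.

\begin{definition}\label{height}
For a nonzero ring spectrum $R$, let $h_R(p)$ be the largest $k$ such that $e^k$ is
nonzero in $\pi_0(R\otimes\Gamma(B;Q^{\otimes k}))$. For the free path fibration of $X$
we denote it by $\zcl_R(X)$.
\end{definition}

Let $F_k$ be the fibre of $e^{k+1}:\one\to Q^{\otimes(k+1)}$. It is the fibrewise
suspension spectrum $\Sigma^\infty_+E^{*(k+1)}$. Consequently
$$h_R(p)\le h_\Sph(p)\le\secat(p).$$

\begin{remark}
The class $e$ is the stable Euler class of \cite{KW}, and a spectral form of the
canonical class of Costa and Farber \cite{CF}. For the based path fibration $h_\Sph$
is the $Q$-category of Scheerer, Stanley and Tanr\'e \cite{SST}.
\end{remark}

We now encode the sequence $F_\bullet$ in a module. Let $\Sph[t]$ be the commutative
ring spectrum $\Sigma^\infty_+\{1,t,t^2,\dots\}$. Tensor products of $\Sph[t]$-modules
are taken over $\Sph[t]$. The cofibre $\Sph[t]/t^s$ is an $\Sph[t]$-algebra, being the
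suspension spectrum of a pointed monoid. So multiplication by $t^s$ is null on $Y/t^s$
for every module $Y$. A sequence of spectra $D_0\to D_1\to\cdots$ gives the module
$\bigoplus D_k$, and this construction takes Day convolution to the tensor product
\cite{Mo}.

A {\it marked module} is an $\Sph[t]$-module $D$ with a class $x\in\pi_0D[1/t]$. The
tensor product of marked modules is marked by $x\otimes x'$. For an $\Sph[t]$-algebra
$K$ put
$$\ell_K(D)=\min\{k\ge0:\ t^kx\ \mbox{lies in the image of}\
\pi_0(D\otimes K)\to\pi_0(D\otimes K)[1/t]\}.$$
The multiplication of $K$ gives $\ell_K(D\otimes D')\le\ell_K(D)+\ell_K(D')$. Also
$\ell_{K'}\le\ell_K$ whenever there is a unit-preserving module map $K\to K'$.

Let $D(p)=\bigoplus_{k\ge0}\Gamma(B;F_k)$. The colimit of the $F_k$ is $\one$, so
$D(p)[1/t]=\Gamma(B;\one)[t^{\pm1}]$, with the $k$-th summand mapping to the coefficient
of $t^k$. We mark $D(p)$ by the unit class. The unit lifts to $R\otimes\Gamma(B;F_k)$
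exactly when $e^{k+1}$ vanishes in $R$-cohomology. Therefore
\begin{equation}\label{hl}
h_R(p)=\ell_{R[t]}(D(p)).
\end{equation}

\begin{lemma}\label{compare}
There are maps of marked modules in both directions between $D(p\times p')$ and
$D(p)\otimes D(p')$.
\end{lemma}
\begin{proof}
Consider sequences $0=G_{-1}\to G_0\to G_1\to\cdots$ of local systems with compatible
maps to $\one$. Call $G$ {\it cellular} for $p$ if every $G_k/G_{k-1}$ has the form
$p_!Z$. Call it {\it acyclic} for $p$ if every map $\one/G_{k-1}\to\one/G_k$ becomes
null after $p^*$.

A cellular sequence $G$ maps to any acyclic sequence $G'$ over $\one$. Indeed, given
$\one/G_{k-1}\to\one/G'_{k-1}$, the composite
$$G_k/G_{k-1}\to\one/G_{k-1}\to\one/G'_{k-1}\to\one/G'_k$$
is null by adjunction, and we obtain $\one/G_k\to\one/G'_k$. The sequence $F_\bullet$
has both properties, since $F_k/F_{k-1}=p_!p^*Q^{\otimes k}$ and $p^*e=0$.

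It remains to show that the external Day convolution $G$ of $F_\bullet(p)$ and
$F_\bullet(p')$ has both properties for $p\times p'$. Its quotients are sums of external
products of the quotients of the factors, so it is cellular. Over $E$ the map
$F_0\to\one$ has a section. Hence $p^*F_\bullet$ is the sum of the constant sequence
$\one$ and a sequence with null transition maps. The latter is a sum of sequences
concentrated at a single index, each of which is a module over $\Sph[t]/t$. Its
convolution with any sequence thus has null transition maps. The same applies to $p'$.
So over $E\times E'$ the map $G\to\one$ has a section and its fibre has null transition
maps. This makes $G$ acyclic.
\end{proof}

\section{A stable product inequality}

In the product inequality one may replace $\secat(p)$ by its lower bound $h_\Sph(p)$,
provided that the other factor is allowed sufficiently many open sets.

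\begin{theorem}\label{stable}
If $\secat(p')\le m$ and $m>\dim B$, then
$$\secat(p\times p')\le h_\Sph(p)+m.$$
Consequently $\secat(p^n)\le n\,h_\Sph(p)+\dim B+1$ for all $n$.
\end{theorem}
\begin{proof}
Put $d=\dim B$, $q=h_\Sph(p)$ and $k=q+m$. Let $\mathcal P$ be the poset of nonempty
subsets $\sigma$ of $[m]=\{0,\dots,m\}$, and let $\Delta^\sigma\subset\Delta^m$ be the
face spanned by $\sigma$. Let $J_\sigma\to B$ be the fibrewise join of $k+1$ copies of
$E\times\sigma\to B$.

It suffices to find a map $\psi:B\times\Delta^m\to J_{[m]}$ over $B$ which takes each
$B\times\Delta^\sigma$ into $J_\sigma$. To see this, let $s_0,\dots,s_m$ be sections of
$p'$ over open sets covering its base $B'$, and let $\phi:B'\to\Delta^m$ be a
subordinate partition of unity. Write
$$\psi(b,\phi(b'))=\sum_{j=0}^k\lambda_j\cdot(y_j,i_j).$$
On the open set where $\lambda_j>0$, the index $i_j$ is locally constant and
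$\phi_{i_j}(b')>0$. So $(y_j,s_{i_j}(b'))$ is a section of $p\times p'$ there. These
$k+1$ open sets cover $B\times B'$.

The simplex $\Delta^\sigma$ is the nerve of the poset of nonempty subsets of $\sigma$.
Hence the space of maps $\psi$ is the homotopy limit of the diagram
$J:(b,\sigma)\mapsto(J_\sigma)_b$ on $B\times\mathcal P$. We show that this limit is
nonempty.

For a space $Z$ let $Z^{st}$ be the homotopy fibre over $1$ of
$\Omega^\infty\Sigma^\infty_+Z\to\Omega^\infty\Sph$. Since $e^{q+1}=0$, the map
$F_q\to\one$ has a section. In other words, the fibrewise stabilization
$(E^{*(q+1)})^{st}$ has a section over $B$.

Triangulate $\Delta^q\times\Delta^m$ by the chains in the poset $[q]\times[m]$. Let
$c_{a,i}$ be the barycentric coordinates of a point $(\mu,\nu)$ in this triangulation.
If $c_{a,i}>0$ then $\mu_a>0$ and $\nu_i>0$. For each $j$, at most one $c_{a,i}$ with
$a+i=j$ is nonzero. Send $(\sum\mu_ay_a,\nu)$ to $\sum c_{a,i}\cdot(y_a,i)$, placing
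$(y_a,i)$ in the join factor numbered $a+i$. This defines maps
$$E^{*(q+1)}\times\Delta^\sigma\to J_\sigma,$$
natural in $\sigma$. The diagram on the left is equivalent to one which is constant in
$\sigma$. So our stable section gives a point of the homotopy limit of $J^{st}$.

Each value of $J$ is a join of $k+1$ nonempty spaces, hence $(k-1)$-connected. By
Freudenthal's theorem the homotopy fibres of $J\to J^{st}$ over the chosen point form a
diagram of $(2k-2)$-connected spaces. Now $B$ has dimension $d$, the nerve of
$\mathcal P$ has dimension $m$, and $d+m-1\le2k-2$. By obstruction theory this diagram
has nonempty homotopy limit, and hence so does $J$.

The last assertion follows by induction on $n$, with $m=nq+d+1$.
\end{proof}

\begin{remark}
That multiplication by a sphere suspends the obstruction is the idea behind Iwase's
examples \cite{I1}; see also \cite{SST}.
\end{remark}

\section{An upper bound from complex cobordism}

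A triangular matrix can be brought close to its diagonal by rescaling the basis. The
next lemma applies this idea to a filtered module, with $t$ as the scaling factor. It
will be used again in Section 6.

\begin{lemma}\label{ext}
Let $D$ be a marked module and let $K_1,\dots,K_r$ be $\Sph[t]$-algebras with
$\ell_{K_i}(D)\le k$. There is a number $s$ with the following property. Suppose that an
$\Sph[t]$-algebra $K$ is, as a module, a retract of a module filtered with $j$
quotients, each of which is a module over some $K_i$. Then
$$\ell_K(D^{\otimes n})\le kn+sj\qquad\mbox{for all }n.$$
\end{lemma}
\begin{proof}
Choose $s\ge0$ and $z\in\pi_0D$ with image $t^{k+s}x$. In $\pi_0(D\otimes K_i)$ the
class $z$ differs from a multiple of $t^s$ by a class killed by a power of $t$. Replacing
$z$ by $t^cz$ and $s$ by $s+c$, we may assume that $z$ is divisible by $t^s$ in every
$\pi_0(D\otimes K_i)$. Put $C=D/t^s$ and let $\bar z:\Sph[t]\to C$ be the reduction of
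$z$.

Call a module $Y$ {\it good} if $\bar z\otimes Y:Y\to C\otimes Y$ is null. Modules over
the $K_i$ are good. If $Y$ is good, then $z\otimes Y=t^sy$ for some $y:Y\to D\otimes Y$.
Iterating $y$, we see that $z^{\otimes n}\otimes Y$ is divisible by $t^{sn}$.

We claim that {\it if $W$ and $Y$ are good and $\delta:W\to Y$ is any map, then the
cofibre of $t^s\delta$ is good.} Fix null-homotopies of $\bar z\otimes W$ and
$\bar z\otimes Y$. Each of them gives an $\Sph[t]$-linear null-homotopy of the map of
mapping spectra
$${\rm Hom}(W,Y)\to{\rm Hom}(W,C\otimes Y),\qquad\delta\mapsto\bar z\otimes\delta.$$
Their difference is an $\Sph[t]$-linear map
$\theta:{\rm Hom}(W,Y)\to{\rm Hom}(\Sigma W,C\otimes Y)$. If $\theta(\delta)=0$, the two
null-homotopies are compatible along $\delta$ and induce one on its cofibre. Now
$\theta(t^s\delta)=t^s\theta(\delta)=0$, because $t^s$ is null on $C$. This proves the
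claim.

Next let $Y$ be filtered with $j$ good quotients. We construct $i:Y\to\tilde Y$ with
$\tilde Y$ good and with $t^{sj}$ null on the cofibre of $i$. For $j=1$ take the
identity. For $j>1$ write $Y$ as the cofibre of $\delta:W\to Y'$, where $W$ is good and
$Y'$ has $j-1$ good quotients. Take $i':Y'\to\tilde Y'$ by induction and let $\tilde Y$
be the cofibre of $t^si'\delta$. It is good by the claim. The maps ${\rm id}_W$ and
$t^si'$ induce $i$. The cofibre of $i$ is that of $t^si'$, which is an extension of the
cofibre of $i'$ and $\tilde Y'/t^s$. So $t^{sj}$ is null on it.

It follows that $t^{sj}\cdot{\rm id}_Y$ factors through the good module $\tilde Y$.
Hence $t^{sj}(z^{\otimes n}\otimes Y)$ is divisible by $t^{sn}$. This passes to the
retract $K$. Evaluating on the unit of $K$ and inverting $t$, we find that
$t^{sj+kn}x^{\otimes n}$ comes from $\pi_0(D^{\otimes n}\otimes K)$.
\end{proof}

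Let $I$ be the fibre of $\Sph\to MU$, and let $P_d$ be the Postnikov truncation of
$\Sph$ with homotopy in degrees $\le d$. We need the quantitative form of the nilpotence
theorem \cite{DHS}, namely the sublinear vanishing curve of the Adams--Novikov spectral
sequence. It is due to Hopkins and Smith; a proof is published in \cite[\S3]{M}.

\begin{theorem}[Hopkins--Smith]\label{HSm}
There is a function $g(d)=o(d)$ such that the composite
$I^{\otimes g(d)}\to\Sph\to P_d$ is null.
\end{theorem}

The statement may be checked one prime at a time. At a prime $l$ the map $I\to\Sph$
factors through the fibre of $\Sph\to BP$, so any $g>d/(2l-3)$ works there. Thus only
finitely many primes matter for a bound $g(d)\le\varepsilon d+O(1)$.

\medskip\noindent{\bf Proof of Theorem \ref{mainA}.}
Since $P_d$ is a ring, Theorem \ref{HSm} shows that $I^{\otimes g(d)}\otimes P_d\to P_d$
is null. So $P_d$ is a retract of the cofibre of this map. That cofibre is filtered with
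the $g(d)$ quotients $MU\otimes I^{\otimes j}\otimes P_d$, $0\le j<g(d)$, which are
$MU$-modules.

Now let $d=\dim B$. The spectra of sections which define $h_R(p^n)$ have no homotopy
below degree $-dn$, so $h_\Sph(p^n)=h_{P_{dn}}(p^n)$. Apply Lemma \ref{ext} to $D(p)$
with $K_1=MU[t]$ and $K=P_{dn}[t]$. By (\ref{hl}) and Lemma \ref{compare},
$$h_\Sph(p^n)\le n\,h_{MU}(p)+s\,g(dn),$$
with $s$ independent of $n$. Theorem \ref{stable} applied to $p^n$ gives
$n\,\bsec(p)=\bsec(p^n)\le h_\Sph(p^n)$. Letting $n\to\infty$ we obtain
$\bsec(p)\le h_{MU}(p)$. This holds for every fibration, in particular for $p^n$. So
\begin{equation}\label{squeeze}
n\,\bsec(p)\le h_{MU}(p^n)\le\secat(p^n)=n\,\bsec(p)+o(n).\qquad\diamond
\end{equation}

\section{Additive lower bounds}

Let $MUP$ be periodic complex cobordism. It is a commutative ring spectrum with
$\pi_*MUP=L[u^{\pm1}]$, where $|u|=2$ and $L=\Z[\xi_1,\xi_2,\dots]$ is the Lazard ring.
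It is a sum of shifts of $MU$, so $h_{MUP}=h_{MU}$. Let
$$A=MUP[t,T_1,T_2,\dots]$$
be the monoid algebra on $t$ and at most countably many further variables of degree
zero. Its homotopy is an integral domain concentrated in even degrees. By a theorem of
Angeltveit \cite[\S3]{A}, the cofibre $A/f$ admits the structure of an $A$-algebra for
every nonzero $f\in\pi_0A$; we choose one. Write $A/(f_1,f_2,\dots)$ for the tensor
product of the $A/f_i$ over $A$.

\begin{definition}\label{valued}
A valued theory is an algebra $V=A/(f_1,f_2,\dots)$, where $f_1,f_2,\dots$ is a regular
sequence in $\pi_0A$, and $\OO=\pi_0A/(f_1,f_2,\dots)$ is the valuation ring of a field
with a real valuation $v$ such that $v(t)=1$.
\end{definition}

Thus $\pi_*V=\OO[u^{\pm1}]$, the ring $\OO[1/t]$ is a field, and $L\to\OO$ is a formal
group law over $\OO$. Lemma \ref{realize} below provides a large supply of such theories.

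For an $A$-module $N$ let $\Lambda(N)$ be the image of $\pi_*N$ in $\pi_*N[1/t]$. Then
$\Lambda(D(p)\otimes V)$ is an $\OO$-submodule of the vector space $V^*(B)[1/t]$. This
is the lattice mentioned in Section 1.

\begin{definition}
Put
$$\secat_V(p)=\inf\{v(a):\ a\in\OO[1/t],\ \ a\cdot1\in\Lambda(D(p)\otimes V)\}.$$
For the free and based path fibrations of $X$ we write $\tc_V(X)$ and $\cat_V(X)$.
\end{definition}

Restriction to a point of $B$ gives a map $D(p)\to\Sph[t]$ taking the marking to $1$. So
only elements $a\in\OO$ occur. On the other hand $a=t^k$ occurs for $k=h_{MU}(p)$.
Therefore
\begin{equation}\label{lower}
0\le\secat_V(p)\le h_{MU}(p)\le\secat(p).
\end{equation}

\begin{example}
Let $\OO=\kappa[t]_{(t)}$, where $\kappa$ is a prime field, and send the $\xi_i$ to
constants. We may take for $V$ a localization of $R[t]$, where $R$ is a periodic form of
ordinary cohomology or of a Morava K-theory. The lattice is then generated by classes
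homogeneous in $t$, and $\secat_V=h_R$. In particular, Farber's lower bound over any
field is at most one of the numbers $\tc_V(X)$.
\end{example}

The next statement, together with (\ref{lower}), proves Theorem \ref{mainB}(a).

\begin{theorem}\label{additive}
$\secat_V(p\times p')=\secat_V(p)+\secat_V(p')$.
\end{theorem}
\begin{proof}
Let $M$ be a right and $M'$ a left $V$-module. We claim that the product map
$$\Lambda(M)\otimes_{\pi_*V}\Lambda(M')\to\Lambda(M\otimes_VM')$$
is an isomorphism. Both sides commute with filtered colimits, so we may assume that $M$
and $M'$ are compact. A valuation ring is coherent, and its finitely presented modules
are sums of cyclic ones. Choosing cyclic generators of the homotopy, we write $M$ and
$M'$ as finite sums of shifts of $V$ and of cofibres $V/a$ with $0\ne a\in\OO$. Any term
involving some $V/a$ vanishes when $t$ is inverted, and contributes to neither side. For
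$M=M'=V$ the claim is clear.

Take $M=D(p)\otimes V$ and $M'=V\otimes D(p')$. The left and right actions of $\pi_*V$
on their homotopy agree, since $\pi_*A\to\pi_*V$ is onto. By the claim and Lemma
\ref{compare}, $\secat_V(p\times p')$ is the infimum of $v(a)$ over all $a$ with
$a\,(x\otimes x')\in\Lambda\otimes_\OO\Lambda'$. Here $\Lambda$, $\Lambda'$ are the
degree zero parts of $\Lambda(M)$, $\Lambda(M')$, and $x$, $x'$ are the markings.

The torsion-free module $\Lambda$ is a directed union of finitely generated free
submodules whose linear span contains $x$, and likewise for $\Lambda'$. For a free module
the infimum in question equals $-\min_iv(x_i)$, where $x_i$ are the coordinates of the
vector. The coordinates of $x\otimes x'$ are $x_ix'_j$, so this quantity is additive.
Passing to the directed unions finishes the proof.
\end{proof}

\section{The best additive bound is sharp}

By (\ref{lower}) and Theorem \ref{additive}, $n\,\secat_V(p)\le\secat(p^n)$. Hence
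$\secat_V(p)\le\bsec(p)$ for all $V$. To find a $V$ giving equality, we will change the
ring $L[t]$ step by step into a valuation ring without lowering the growth rate.

\begin{remark}
The model is Rees's theorem \cite{Re} that the asymptotic order of an element along an
ideal is computed by valuations. The ways of changing the ring are suggested by descent
for blow-ups \cite{BS} and by the arc-topology \cite{BM}.
\end{remark}

In this section $\OO$ denotes an arbitrary ordinary commutative $L[t]$-algebra. Suppose
first that it has a finite presentation $\pi_0A/(f_1,\dots,f_r)$, with finitely many
variables and nonzero $f_i$. We call $K=A/(f_1,\dots,f_r)$ a {\it model} of $\OO$. The
sequence $f_i$ need not be regular.

\begin{lemma}\label{model}
Let $K$, $K'$ be models of $\OO$, $\OO'$. If there is an $L[t]$-algebra map
$\OO\to\OO'$, then $\ell_{K'}\le\ell_K$.
\end{lemma}
\begin{proof}
Let $\phi_j\in\pi_0A'$ represent the images of the variables $T_j$ of $A$. Adjoin the
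variables $T_j$ and the relations $T_j-\phi_j$ to the presentation of $\OO'$. The new
model $K''$ is equivalent to $K'$, and it is an $A$-algebra in which each $f_i$ is zero.
So the unit $A\to K''$ extends over each $A/f_i$. Multiplying the extensions gives a
unit-preserving module map $K\to K''$.
\end{proof}

Thus $\ell_\OO=\ell_K$ depends only on $\OO$. For general $\OO$ let $\ell_\OO$ be the
minimum of $\ell_{\OO'}$ over all finitely presented $\OO'$ mapping to $\OO$. Fix
$D=D(p)$ and put
$$\rho(\OO)=\inf_n\frac{\ell_\OO(D^{\otimes n})}{n}
=\lim_n\frac{\ell_\OO(D^{\otimes n})}{n}.$$
The number $\rho$ does not increase along algebra maps. Its value on a filtered colimit
is the infimum of its values on the terms. By (\ref{hl}), Lemma \ref{compare} and
(\ref{squeeze}),
$$\rho(L[t])=\bsec(p).$$
If $t$ is zero or invertible in $\OO$, then $\rho(\OO)=0$.

\begin{lemma}\label{covers}
Let $a,b\in\OO$.

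(a) If $ab=0$, then $\rho(\OO)=\max\{\rho(\OO/a),\rho(\OO/b)\}$.

(b) $\rho(\OO)=\max\{\rho(\OO[T]/(aT-b)),\ \rho(\OO[T]/(bT-a))\}$.

(c) If $f\in\OO[T]$ is monic of positive degree, then $\rho(\OO[T]/f)=\rho(\OO)$.

(d) If $a$ is divisible by every power of $t$, then $\rho(\OO/a)=\rho(\OO)$.

(e) If every power of $a$ divides $t$, then $\rho(\OO[1/a])=\rho(\OO)$.
\end{lemma}
\begin{proof}
In each case we only have to bound $\rho(\OO)$ from above. Statements (a)--(c) pass to
filtered colimits, so for them we assume that $\OO$ has a model $K$. After enlarging the
presentation we may assume that $a$ and $b$ are variables.

(a) Include $ab$ among the relations. The cofibre sequence $A/a\to A/ab\to A/b$ exhibits
$K$ as an extension of models $K_1$, $K_2$ of $\OO/a$, $\OO/b$. Given $\beta$ greater
than the maximum, choose $m$ and $k\le\beta m$ with $\ell_{K_i}(D^{\otimes m})\le k$ for
$i=1,2$. Lemma \ref{ext} gives $\ell_K(D^{\otimes mn})\le kn+O(1)$. Hence
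$\rho(\OO)\le\beta$.

(b) Multiplication by $aT-b$ maps the first of the diagrams
$$A[T]\to A[T^{\pm1}]\leftarrow T^{-1}A[T^{-1}],\qquad
A[T]\to A[T^{\pm1}]\leftarrow A[T^{-1}]$$
to the second. Their pullbacks are $0$ and $A$. Take cofibres and tensor with $K$ over
$A$. We find that $K$ is the pullback of $K_1\to K_1[1/T]\leftarrow K_2$, where $K_1$,
$K_2$ are models of the two algebras in (b). So $K$ is filtered with three quotients,
each a module over $K_1$ or $K_2$. Conclude as in (a).

(c) The module $A[T]/f$ is free over $A$ with $1$ in a basis. So there is a
unit-preserving map $K[T]/f\to K$.

(d) Suppose that $\ell_{\OO/a}(D^{\otimes m})\le k$. Then
$\ell_{K/a}(D^{\otimes m})\le k$ for a model $K$ of some finitely presented
$\OO'\to\OO$, in which $a$ is a variable. As in the proof of Lemma \ref{ext}, choose $s$
and a lift $z\in\pi_0D^{\otimes m}$ of $t^{k+s}x^{\otimes m}$ whose reduction $\bar z$
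vanishes in $\pi_0(C\otimes K/a)$, where $C=D^{\otimes m}/t^s$. Then $\bar z$ is divisible
by $a$ in $\pi_0(C\otimes K)$. Since $t^s$ is null on $C$, it is divisible by $a-t^sT$ in
$\pi_0(C\otimes K[T])$. Hence $\ell_{\OO''}(D^{\otimes m})\le k$ for
$\OO''=\OO'[T]/(a-t^sT)$. This algebra maps to $\OO$.

(e) Suppose that $\ell_{\OO[1/a]}(D^{\otimes m})\le k$. Then, for some $c$ and a model $K$
of some $\OO'\to\OO$ containing $a$, the class $a^ct^kx^{\otimes m}$ comes from
$\pi_0(D^{\otimes m}\otimes K)$. Take its $j$-th tensor power, pass to
$\OO'[T]/(a^{cj}T-t)$, which maps to $\OO$, and multiply by $T$. This gives
$\ell_\OO(D^{\otimes mj})\le kj+1$ for every $j$. So $\rho(\OO)\le k/m$.
\end{proof}

\begin{lemma}\label{realize}
Let $\OO$ be an $L[t]$-algebra which is the valuation ring of a real valuation $v$ on a
countable algebraically closed field, with $v(t)=1$. Then $\OO=\pi_0V$ for a valued
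theory $V$.
\end{lemma}
\begin{proof}
We use de Jong's theorem \cite[Theorems 4.1 and 8.2]{dJ}: an integral affine scheme of
finite type over $\Z$ is the image of a regular integral scheme under a proper
generically finite map.

Enumerate $\OO$. We construct regular rings of finite type
$\Z=\OO_0\to\OO_1\to\cdots$ mapping to $\OO$. Given $\OO_i$, let $\OO'\subset\OO$ be
generated by its image and the $i$-th element of $\OO$. Let $Z\to{\rm Spec}\,\OO'$ be
given by de Jong's theorem. The map ${\rm Spec}\,\OO\to{\rm Spec}\,\OO'$ lifts to $Z$: at
the generic point because the field is algebraically closed, and then everywhere by
properness. The lift lands in an affine open subset with ring
$\OO_i[T_1,\dots,T_c]/J$. This ring and $\OO_i[T_1,\dots,T_c]$ are both regular. So $J$
is generated by a regular sequence after inverting some polynomial $f$ which maps to a
unit of $\OO$. Put $\OO_{i+1}=\OO_i[T_1,\dots,T_c,1/f]/J$. It is the quotient of a
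polynomial ring over $\OO_i$ by a regular sequence, beginning with $fT_0-1$.

Since $\OO_i\to\OO_{i+1}$ factors through $\OO'$, the colimit of the $\OO_i$ is $\OO$.
So $\OO$ is the quotient of $\Z[T_1,T_2,\dots]$ by a regular sequence. Finally adjoin the
variables $t,\xi_1,\xi_2,\dots$, and insert relations equating each of them to a
polynomial in the $T_j$ which represents its image in $\OO$. The sequence stays regular.
\end{proof}

\noindent{\bf Proof of Theorem \ref{mainB}(b).}
Put $\rho=\bsec(p)$. If $\rho=0$, any $V$ will do. Assume that $\rho>0$.

Start from $L[t]$ and apply Lemma \ref{covers}(a)--(c) repeatedly, each time passing to
an algebra with the same value $\rho$. All these algebras are countable. We can
therefore arrange that every pair of elements, every relation $ab=0$ and every monic
polynomial which appears at some stage is treated at a later one. The colimit $\OO$
satisfies $\rho(\OO)=\rho>0$, so it is nonzero and $t$ is neither zero nor a unit. It is
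a domain by (a) and a valuation ring by (b). By (c), all its nonconstant monic
polynomials have roots.

Divide $\OO$ by the prime ideal $\bigcap_jt^j\OO$, and then localize at the prime ideal
$\sqrt{(t)}$. By (d), (e) and passage to filtered colimits, neither step changes $\rho$.
The result, again denoted by $\OO$, is a countable valuation ring of rank one with
algebraically closed fraction field. Normalize its valuation by $v(t)=1$, and let $V$ be
given by Lemma \ref{realize}.

Suppose that $\secat_V(p)<\rho$. Then $ax\in\Lambda(D\otimes V)$ for some $a$, and
$v(a)<k/m<\rho$ for some positive integers $k,m$. Since $a^m$ divides $t^k$, the class
$t^kx^{\otimes m}$ comes from $\pi_0(D^{\otimes m}\otimes V)$. But $V$ is a filtered
colimit of models of finitely presented algebras mapping to $\OO$. So the class already
lifts over one of these models, and $\rho(\OO)\le k/m<\rho$. This contradiction shows
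that $\secat_V(p)=\bsec(p)$. $\diamond$

\section{Examples}

Farber's lower bound for an even sphere depends on the characteristic of the field. The
numbers $\tc_V$ interpolate between its two values.

\begin{theorem}\label{spheres}
For every valued theory $V$ and $m\ge1$ one has $\cat_V(S^m)=1$ and
$$\tc_V(S^m)=\left\{\begin{array}{ll}1,&\mbox{for $m$ odd},\\
\max\{1,\,2-v(2)\},&\mbox{for $m$ even.}\end{array}\right.$$
\end{theorem}
\begin{proof}
Let $y$ be a stable cohomotopy class of $B$ which is a product of $j$ zero-divisors. It
factors through $\one/F_{j-1}$, and so induces a map from $D(p)$ to a shift of
$t^j\Gamma(B;\one)[t]$ taking the marking to $y$. Hence $a\cdot1\in\Lambda(D(p)\otimes V)$
implies that $ay\in t^jV^*(B)$ modulo torsion.

Let $\iota$ be the identity class of $S^m$ and $\bar\iota=\iota\times1-1\times\iota$.
Taking $y=\iota$ and $y=\bar\iota$ gives $\cat_V\ge1$ and $\tc_V\ge1$. For $m$ even,
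$y=\bar\iota^{\,2}=-2\,\iota\times\iota$ gives $\tc_V\ge2-v(2)$. By (\ref{lower}) and
\cite[Theorem 8]{F1}, only the upper bound for $\tc_V$ with $m$ even remains.

Let $D=\bigoplus D_k$ be the module of the free path fibration, and let $z\in\pi_0D_2$
lift the unit. The spectrum $\Gamma(B;Q^{\otimes3})$ is $(m-1)$-connected, so
$$\pi_0(D_2/D_1)=\pi_0\Gamma(B;Q^{\otimes2})=H^{2m}(S^m\times S^m;\Z).$$
Here $z$ corresponds to $e^2=\pm2\,\iota\times\iota$. Thus $z$ is divisible by $2$ in
$\pi_0(D/t)$. Put $H=\pi_0(D\otimes V)$. The inclusion of $H/tH$ in
$\pi_0(D/t\otimes V)$ is pure, because the corresponding inclusion splits for shifts of
$V$ and $V/a$, hence for all compact $V$-modules. So $z\in2H+tH$, and
$\tc_V(S^m)\le2-\min\{v(2),1\}$.
\end{proof}

By Theorems \ref{mainB} and \ref{spheres}, $\bcat(X\times S^m)=\bcat(X)+1$ for all $X$
and $m\ge1$. So Ganea's formula, which fails for $\cat$ \cite{I1}, holds per factor.

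We can now answer the question about $Sp(2)$ from Section 1.

\begin{theorem}
For every $m\ge1$ one has $\tc(Sp(m)^n)=mn+o(n)$.
\end{theorem}
\begin{proof}
For a connected Lie group $\tc=\cat$ by \cite{F2}, and the rational cup-length gives
$\cat(Sp(m)^n)>mn$. Let $p$ be the based path fibration of $Sp(m)$. By Theorem
\ref{mainA} it suffices to show that $h_{MU}(p)\le m$.

Local systems of $MU$-modules on $Sp(m)$ are modules over
$R=MU\otimes\Sigma^\infty_+\Omega Sp(m)$. The ring $H_*(\Omega Sp(m);\Z)$ is polynomial
on $m$ even generators \cite{KK}. So the commutative ring $\pi_*R$ is polynomial over
$\pi_*MU$ on $m$ generators, and $\pi_*MU$ has a Koszul resolution of length $m$ over it.
It follows that a composite of $m+1$ maps of $R$-modules starting at $MU$, each zero on
homotopy, is null \cite{Ch}. The class $e^{m+1}$ is such a composite.
\end{proof}

Rudyak \cite{Ru} asked whether a map of degree one can raise the category; for $\tc$ see
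\cite{RS}. The positive results of \cite{Ru} and \cite{DS} for stably parallelizable
manifolds and for normal maps assume a bound on the dimension. No such bound is needed
per factor.

\begin{theorem}
Let $f:M\to N$ be a map of degree one between closed connected oriented smooth
manifolds, with $M$ stably almost complex. Then $\btc(M)\ge\btc(N)$ and
$\bcat(M)\ge\bcat(N)$.
\end{theorem}
\begin{proof}
We use the duality argument of \cite{Ru}. The image $f_*[M]$ of the $MU$-fundamental
class is an $MU$-fundamental class of $N$. Cap product with it is an isomorphism for
every local system of $MU$-modules. Since $f_*(f^*y\cap[M])=y\cap f_*[M]$, the map $f^*$
is injective for all such systems. The same holds for the powers of $f$. Zero-divisors
pull back to zero-divisors, so $\zcl_{MU}(M^n)\ge\zcl_{MU}(N^n)$, and likewise for the
cup-length. Apply Theorem \ref{mainA}.
\end{proof}

\begin{example}
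Ordinary cohomology cannot replace $MU$ in Theorem \ref{mainA}. Let $f:P'\to P$ be the
suspension of a map of connected finite complexes. Let $w:\Sigma P\to P\vee S^2$ be the
Whitehead product, whose mapping cone is $P\times S^2$. Let $X_0$ be the mapping cone of
$w\circ\Sigma f$, and put $X=X_0\vee S^3$.

Let $p$ be the based path fibration of $X$. The join $E^{*2}$ has a section over the
suspension $P\vee S^2\vee S^3$. The obstruction to extending it over $X$ is the image of
the Hopf invariant $H(w\circ\Sigma f)=H(w)\circ\Sigma f$, see \cite{I2}. Hence
$h_R(p)\le1$ whenever $R\otimes f=0$. In that case $\zcl_R(X^n)\le h_R(p^{2n})\le2n$.

On the other hand, consider the stable classes $a$, $b$, $c$ given by the natural maps
from $X$ to $P$, $S^2$, $S^3$. The product of the three zero-divisors
$a\times1-1\times a$, $b\times1-1\times b$, $c\times1-1\times c$ restricts to
$\pm ab\times c$ on $X_0\times S^3$. The class $ab$ is the collapse $X_0\to\Sigma^2P'$,
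which splits stably, followed by $\Sigma^2f$. If $f$ is nonzero in some Morava K-theory,
the K\"unneth formula therefore gives $\tc(X^n)>3n$.

Take for $f$ a high iterate of a $v_h$ self-map of a finite complex of type $h\ge1$
\cite{HS}, suitably suspended. Then $H\Z\otimes f=0$ for reasons of dimension. We obtain
$\zcl_{H\Z}(X^n)\le2n$, while $\btc(X)\ge3$.

If instead $f$ is a map of spheres in a positive stem, then $MU\otimes f=0$. Theorem
\ref{mainA} gives $\btc(X)\le2$, so a smash power of $f$ is stably null. Thus Theorem
\ref{mainA} implies Nishida's nilpotence theorem, and its proof cannot avoid an input of
this depth.
\end{example}

\section{Motion planning for a long robot arm}

Consider an arm with $n$ joints, in the absence of obstacles. Suppose that the joints are
of finitely many types, with configuration spaces $X_1,\dots,X_k$, and that $n_i$ of them
have type $i$.

\begin{theorem}
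Fix connected finite complexes $X_1,\dots,X_k$. Uniformly in $n_1+\dots+n_k=n$,
$$\tc(X_1^{n_1}\times\dots\times X_k^{n_k})=\max_V\sum_{i=1}^kn_i\,\tc_V(X_i)+o(n).$$
\end{theorem}
\begin{proof}
The maximum is a lower bound by Theorem \ref{mainB}(a). For the upper bound fix an
integer $q\ge1$, put $m=\lceil n/q\rceil$, and write $n_i=ma_i+r_i$ with $0\le r_i<m$.
Then $\sum a_i\le q$, so $Y=\prod X_i^{a_i}$ is one of finitely many spaces. By Theorem
\ref{mainB},
$$\tc(Y^m)=\max_V\sum_ima_i\,\tc_V(X_i)+o(n)\le\max_V\sum_in_i\,\tc_V(X_i)+o(n).$$
Fewer than $km$ factors remain. By the product inequality they add at most
$km\max_i\tc(X_i)$. Divide by $n$, let $n\to\infty$, and then let $q\to\infty$.
\end{proof}

For $X_1=S^1$ and $X_2=S^2$, Theorem \ref{spheres} shows that the maximum is $n_1+2n_2$,
attained when $v(2)=0$. This agrees with Farber's values $n+1$ and $2n+1$ for the planar
and spatial arms.

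\end{document}
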